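# Exponential mixing for the hyperbolic Φ⁴ model on the real line with non-convex potentials and non-conservative forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the damped nonlinear wave equation on the whole real line, driven by space-time white noise. For multi-well potentials of at most quartic growth and for every friction $\gamma>0$, we prove that the Gibbs measure is the only tempered invariant measure. It attracts every tempered initial state exponentially fast in a local $L^1$ Wasserstein distance, with a rate of the optimal order $\min(\gamma,\gamma^{-1})$. No smallness condition is imposed on the potential or on the inverse temperature. Uniqueness and exponential mixing persist under non-gradient forces of arbitrary strength with a square integrable spatial profile. The proof combines a pathwise contraction, which removes the singular part of the initial state, with an entropy contraction that is uniform in the volume.

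***Key words:*** stochastic wave equation, infinite volume, exponential mixing, hypocoercivity, coupling, non-equilibrium steady state.

***Mathematics Subject Classification:*** 60H15, 35L71, 37A25, 82C31.

## 1 Introduction

The subject of this paper is the long-time behaviour of the stochastic damped wave equation
$$\partial_t^2u+\gamma\,\partial_tu-\partial_x^2u+\nabla V(u)=g(x,u)+\sqrt{2\gamma}\,\xi,\qquad t\ge0,\ x\in\mathbb R,\tag{1.1}$$
where $u$ takes values in $\mathbb R^n$, $\gamma>0$ is the friction and $\xi$ is an $\mathbb R^n$-valued space-time white noise. We call $V$ the *potential* and $g$ the *driving force*. For $g\equiv0$ and a quartic double well $V$, (1.1) is the hyperbolic $\Phi^4_1$ model.

For the pair $(u,v)=(u,\partial_tu)$, equation (1.1) is a second-order Langevin dynamics with infinitely many degrees of freedom. It describes an elastic string on a multi-well substrate in a heat bath, and it arises in canonical stochastic quantisation [22]. If $g\equiv0$, the natural stationary state is the Gibbs measure, formally given by
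$$\mu(\mathrm du\,\mathrm dv)\propto\exp\Big(-\int_{\mathbb R}\big(\tfrac12|\partial_xu|^2+V(u)+\tfrac12|v|^2\big)\mathrm dx\Big)\,\mathrm du\,\mathrm dv.\tag{1.2}$$
Its study for one-dimensional wave equations goes back to McKean and Vaninsky [19]. Since (1.2) has no phase transition, one expects $\mu$ to attract all reasonable solutions, however deep the wells and however weak the friction. If $g$ is not a gradient, there is in general no formula for a stationary state.

On bounded domains, the ergodic theory of damped wave equations is well developed. For spatially regular noise, exponential mixing is shown in [17, 15]. For space-time white noise, Tolomeo proved unique ergodicity for the cubic equation on the circle [24] and ergodicity of the hyperbolic $P(\Phi)_2$ model on the torus [25]. Seong [23] obtained an exponential rate for the sine-Gordon equation on the circle.

Less is known in infinite volume. Gao [9] proved polynomial mixing on the line for noise of finite energy, which is not translation invariant. Oh, Tolomeo, Wang and Zheng [20] constructed invariant Gibbs dynamics on the plane, without a statement on uniqueness or convergence. To our knowledge, neither uniqueness of the invariant measure nor convergence to it has been established for (1.1) with a non-convex potential.

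Closest to our work is the paper of Bauerschmidt, Dagallier and Weber [2] on the *parabolic* $\varphi^4_2$ dynamics. They follow the strategy of Holley and Stroock [11], which needs a bound on the propagation speed, a bound on the relative entropy at a positive time, and entropy decay uniformly in the volume. For (1.1) the first ingredient is immediate, but the second one is false: the relative entropy can be infinite at all times, see Remark 4. The third one is a hypocoercivity problem. The entropic method of Villani [26] and the coupling of [8] require Lipschitz forces, whereas here both $\partial_x^2$ and $\nabla^2V$ are unbounded. Lu [16] and Li and Lu [13] recently obtained entropy decay and hypercontractivity for convex potentials, with constants that involve no upper Hessian bound. In [14], they treat semiconvex potentials whose curvature bound is compatible with the constant of a transportation inequality. Deep wells require an arbitrary lower Hessian bound.

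Our first main result states that, for $g\equiv0$, the law at time $t$ of the solution started in $z$ satisfies
$$d_R(\delta_zP_t,\mu)\le C\sqrt R\;M_{R+t+1}(z)^{1/\beta}\,e^{-ct},\qquad c=c_0\min(\gamma,\gamma^{-1}).$$
Here $d_R$ is a Wasserstein distance on the window $[-R,R]$, and $M_R(z)$ is a $\beta$-Hölder norm of the initial state on this window. Our second main result gives the same bound, with a different rate, for a driving force of arbitrary strength that is square integrable in $x$. The limit is then a unique non-equilibrium steady state, which has finite entropy relative to $\mu$.

**Notation:** We write $H(\nu|\varrho)$ for the relative entropy and $\mathcal I(\nu|\varrho)$ for the relative Fisher information. A measure $\varrho$ satisfies $\mathrm{LSI}(\alpha)$ if $H(\cdot|\varrho)\le\mathcal I(\cdot|\varrho)/(2\alpha)$. We set $\|\nu-\varrho\|_{\rm TV}=\sup_\Gamma|\nu(\Gamma)-\varrho(\Gamma)|$. We use Pinsker's inequality and the variational formula
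$$H(\nu|\varrho)=\sup_\psi\Big\{\int\psi\,\mathrm d\nu-\log\int e^\psi\mathrm d\varrho\Big\}.\tag{1.3}$$
Unless stated otherwise, constants $C$ may depend on $V,g,\gamma,\beta,n$, but not on the time, the volume, the window or the initial state.

**Outline of the paper:** Section 2 contains the framework and the result for $g\equiv0$, and Section 3 the result with a driving force. In Section 4, we state the finite volume estimates and construct the coupling. All proofs are collected in Section 5.

## 2 Convergence to the Gibbs measure

### 2.1 Framework

**Assumption 1.** The potential $V\in\mathcal C^2(\mathbb R^n)$ is nonnegative, and there are $m,\ell,C_V>0$ and $K\ge1$ such that

1. $V=V_c+V_b$ with $V_c,V_b\in\mathcal C^2$, $\nabla^2V_c\ge m^2\,\mathrm{Id}$ and $|\nabla V_b|\le\ell$;
2. $\nabla^2V\ge-K\,\mathrm{Id}$;
3. $\|\nabla^2V(a)\|^2\le C_V(1+V(a'))$ whenever $|a-a'|\le1$.

By Taylor's formula, (3) implies $V(a)\le C(1+|a|^4)$.

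**Example 1 (Double well).** If $V$ is strongly convex outside a ball, then (1) holds with $V_b(a)=-\ell\sqrt{1+|a|^2}$ for large $\ell$. Hence Assumption 1 holds for $V(a)=\lambda(|a|^2-\sigma^2)^2/4$ with any $\lambda,\sigma>0$. Rescaling $u$ absorbs any temperature into $\lambda$ and $\sigma$. Tilted double wells and all massive sine-Gordon potentials are covered as well.

The state space $\mathcal X$ consists of the pairs $z=(u,v)$ in which $u$ is continuous and $v$ is the distributional derivative of a continuous function. We describe $v$ through a primitive $w$ of $v+\gamma u/2$, defined up to a constant. For $R\ge1$ set
$$|z|_R=\sup_{|x|\le R}|u(x)|+\sup_{|x|,|y|\le R}|w(x)-w(y)|,\qquad d_R(\nu,\nu')=\inf\mathbb E\big[1\wedge|z-z'|_R\big],$$
where the infimum runs over all couplings of $\nu$ and $\nu'$. Fix $\beta\in(0,1/2)$ and let
$$M_R(z)=1+\sup_{|x|\le R}|u(x)|+\sup_{\substack{|x|,|y|\le R\\0<|x-y|\le1}}\frac{|u(x)-u(y)|+|w(x)-w(y)|}{|x-y|^\beta}.$$
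A state is *tempered* if $R^{-1}\log M_R(z)\to0$ as $R\to\infty$. A probability measure is tempered if it is concentrated on tempered states.

Let $S(t)$ be the solution operator of $(\partial_t+\gamma/2)^2u=\partial_x^2u$. It is given by
$$(u\pm w)(t,x)=e^{-\gamma t/2}(u\pm w)(0,x\pm t).\tag{2.1}$$
A solution to (1.1) is a continuous adapted $\mathcal X$-valued process such that
$$z_t=S(t)z_0+\int_0^tS(t-s)\Big(0,\ \big[\tfrac{\gamma^2}4u_s-\nabla V(u_s)+g(\cdot,u_s)\big]\mathrm ds+\sqrt{2\gamma}\,\xi(\mathrm ds)\Big).\tag{2.2}$$
The stochastic integral has a continuous version. Picard iteration gives a unique solution in each backward light cone for as long as $u$ stays bounded there. This solution depends only on the data and the noise in the cone, and it is continuous in the data. We write $P_t$ for the transition function if $g\equiv0$, and $Q_t$ in general.

Let $\psi_0$ be the positive normalised ground state of $-\frac12\Delta+V$ on $\mathbb R^n$. The rigorous meaning of (1.2) is as follows: under $\mu$, the field $u$ is the stationary diffusion $\mathrm du=\nabla\log\psi_0(u)\mathrm dx+\mathrm dB_x$, and $v$ is an independent white noise.

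### 2.2 Idea of the coupling

By (2.1), the free flow contracts every difference of states in the supremum norm, but it does not smooth. Relative entropy has the opposite features: it captures the transitions between wells, but it is infinite for deterministic data.

We use both, on an interval whose length is proportional to $t$. The initial state is split into a random state of finite entropy and a remainder of norm at most one. The remainder is propagated by the free flow. It then acts on the other part only through an exponentially small force, which is paid for in entropy.

### 2.3 An exponential mixing result

**Theorem 2 (Convergence to equilibrium).** *Suppose that Assumption 1 holds, $g\equiv0$ and $\gamma>0$. Then (1.1) has a unique global solution for every $z\in\mathcal X$. For all $R\ge1$ and $t\ge0$,*
$$d_R(\delta_zP_t,\mu)\le C\sqrt R\;M_{R+t+1}(z)^{1/\beta}e^{-ct},\qquad c=c_0\min(\gamma,\gamma^{-1}),$$
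*where $c_0>0$ depends only on $m$, $\ell$ and $K$. Moreover, $\mu$ is the unique tempered invariant probability measure.*

*Proof.* See Section 5.5. ∎

**Remark 3 (Optimality).** Let $V(a)=m^2|a|^2/2$. For constant initial data, the mean of $u$ solves $y''+\gamma y'+m^2y=0$, so the rate cannot exceed $\min(\gamma/2,2m^2/\gamma)$. Shifting $\mu$ by a static solution $e^{mx}a$ gives further invariant measures. Hence some growth condition is necessary for uniqueness.

**Remark 4 (No convergence in total variation).** If $z=0$, then $x\mapsto u_t(x)$ has quadratic variation $(1-e^{-\gamma t})\mathrm{Id}$ per unit length. Thus $\delta_0P_t$ and $\mu$ are mutually singular on every window and at every time.

## 3 Convergence under non-conservative forces

**Assumption 2.** The force $g:\mathbb R\times\mathbb R^n\to\mathbb R^n$ is measurable and Lipschitz continuous in the second variable, uniformly in the first. The profile $G(x)=\sup_a|g(x,a)|$ belongs to $L^2(\mathbb R)$.

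**Example 5 (Local stirring).** For $n=2$, the force $g(x,a)=\theta\,\mathbf 1_{\{|x|\le x_0\}}(-a_2,a_1)/\sqrt{1+|a|^2}$ is not a gradient. It satisfies Assumption 2 for all $\theta,x_0>0$.

**Theorem 6 (Convergence to the non-equilibrium steady state).** *Suppose that Assumptions 1 and 2 hold and $\gamma>0$. Then (1.1) has a unique global solution for every $z\in\mathcal X$, and it has a unique tempered invariant probability measure $\pi$. This measure satisfies $H(\pi|\mu)<\infty$. There is $c>0$ such that for all $R\ge1$ and $t\ge0$,*
$$d_R(\delta_zQ_t,\pi)\le C\sqrt R\;M_{R+t+1}(z)^{1/\beta}e^{-ct}.$$

*Proof.* See Section 5.5. ∎

**Remark 7.** We do not treat potentials of more than quartic growth, nor driving forces that are extensive in $x$. The growth restriction enters essentially in (5.8).

## 4 Finite volume estimates and coupling

### 4.1 Dynamics on an interval

For $L\ge1$, we consider (1.1) on $I_L=[-L,L]$ with a Dirichlet condition at $-L$ and a Neumann condition at $L$. Let $\mathcal X_L$ be the space of states on $I_L$ with $u(-L)=0$, normalised by $w(L)=0$. We equip it with the norm $\|z\|=\max_\pm\sup_{I_L}|u\pm w|$.

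Formulae (2.1) and (2.2) remain valid if $u$, the forces and the noise are extended oddly at $-L$ and evenly at $L$, and $w$ with the opposite parities. Hence
$$\|S(t)z\|\le e^{-\gamma t/2}\|z\|.\tag{4.1}$$
We denote the transition functions by $P^L_t$ and $Q^L_t$, and the norm of $L^2(I_L)$ by $\|\cdot\|_2$.

Let $\mathbb W$ be the Wiener measure on paths with $u(-L)=0$, and let $\mathcal V(u)=\int_{I_L}V(u)\,\mathrm dx$. Define
$$\mu_L=Z_L^{-1}e^{-\mathcal V(u)}\,\mathbb W(\mathrm du)\otimes\text{(white noise)}.$$
Since $\mathbb W(\sup|u|\le1)\ge e^{-CL}$, we have $e^{-CL}\le Z_L\le1$. Let $(e_j)$ be the orthonormal eigenfunctions of $-\partial_x^2$ with our boundary conditions, with increasing eigenvalues $\omega_j^2$. Let $\rho_N$ be the law of $q=(\int ue_j)_{j\le N}\in\mathbb R^{nN}$ under $\mu_L$.

We repeatedly use the following consequence of Girsanov's theorem, see [12]. Let $\mathbf P_\nu$ be the law on $[0,t]$ of the maximal solution with initial law $\nu$, either with or without $g$. If $z$ has initial law $\nu$ and solves the same equation with an additional adapted force $b$, then
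$$H(\mathrm{Law}(z)\,|\,\mathbf P_\nu)\le\frac1{4\gamma}\,\mathbb E\int_0^t\|b_s\|_2^2\,\mathrm ds.\tag{4.2}$$
Indeed, the maximal solution is a measurable function of the initial state and the noise, and $b$ shifts the noise by $b/\sqrt{2\gamma}$.

### 4.2 Functional inequalities

**Lemma 8.** *There is $\alpha\in(0,1]$, depending only on $m,\ell,K$, such that $\rho_N$ satisfies $\mathrm{LSI}(\alpha)$ for all $L$ and $N$.*

Related inequalities are known for one-dimensional lattices [27] and for $\varphi^4$ measures [1]. Our proof covers vector-valued fields and potentials without symmetry.

The next lemma concerns the Langevin dynamics on $\mathbb R^{2d}$,
$$\mathrm dq=p\,\mathrm dt,\qquad\mathrm dp=-(\nabla U(q)+\gamma p)\,\mathrm dt+\sqrt{2\gamma}\,\mathrm dB_t,\tag{4.3}$$
with semigroup $P^U_t$ and invariant measure $\mu_U=e^{-U}\otimes\mathcal N(0,\mathrm{Id})$.

**Lemma 9.** *Let $U$ be smooth, with bounded derivatives of every order at least two. Suppose that $\nabla^2U\ge-K\,\mathrm{Id}$ with $K\ge1$, and that $e^{-U}$ is a probability density satisfying $\mathrm{LSI}(\alpha)$. Set*
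$$\delta=\tfrac12(1-e^{-2\alpha/K}),\qquad T=32(\gamma+\gamma^{-1})/\delta,\qquad\Lambda=2/\delta.$$
*Then $\|P^U_T\varphi\|_{L^{2\Lambda}(\mu_U)}\le\|\varphi\|_{L^\Lambda(\mu_U)}$ for all $\varphi$.*

For convex $U$, hypercontractivity is due to Li and Lu [13]. We use their forward-backward interpolation and the second variation computed by Lu [16]. To allow arbitrary $K$, we replace their Wasserstein distance to equilibrium by the Moreau–Yosida envelope of the entropy.

Outside Lemma 9 and its proof, $T$ and $\Lambda$ denote the constants belonging to the pair $(2K,\alpha/2)$, with $\alpha$ from Lemma 8.

**Lemma 10 (Entropy contraction).** *Let $g\equiv0$. The solution with initial law $\mu_L$ is global and stationary. If $z$ solves the equation on $I_L$ with an additional adapted force $b$, then*
$$H(\mathrm{Law}(z_T)|\mu_L)\le\frac12H(\mathrm{Law}(z_0)|\mu_L)+\frac\Lambda{4\gamma}\,\mathbb E\int_0^T\|b_s\|_2^2\,\mathrm ds.\tag{4.4}$$

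### 4.3 Coupling

Set $A=\Lambda T\|G\|_{L^2(\mathbb R)}^2/(4\gamma)$.

**Lemma 11.** *There is a $Q^L$-invariant probability measure $\pi_L$ with $H(\pi_L|\mu_L)\le2A$. For some $c'>0$ independent of $L$, and all $\nu$,*
$$\|\nu Q^L_t-\pi_L\|_{\rm TV}\le C\,(1+H(\nu|\mu_L))^{1/2}e^{-c't}.$$
*If $g\equiv0$, then $\pi_L=\mu_L$ and one can take $c'=(\log2)/(2T)$.*

Fix $z\in\mathcal X_L$ and let $\mathcal B_z$ be the closed unit ball around $z$. Since $\mu_L$ has full support,
$$\mathcal E_L(z)=L-\log\mu_L(\mathcal B_z)$$
is finite. Let $(z_t)$ be the solution started in $z$. Let $\tilde z_0$ have law $\mu_L(\cdot\,|\mathcal B_z)$ and be independent of the noise, and define
$$\tilde z_t=z_t-S(t)(z-\tilde z_0).\tag{4.5}$$

**Lemma 12.** *The solution $(z_t)$ is global. With $c=\min(\gamma/5,c'/3)$,*
$$\|z_t-\tilde z_t\|\le e^{-\gamma t/2}\quad\text{and}\quad\|\mathrm{Law}(\tilde z_t)-\pi_L\|_{\rm TV}\le C\,\mathcal E_L(z)^{1/2}e^{-ct}.$$

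Controlling a modified process by Girsanov's theorem is in the spirit of asymptotic couplings [10] and of [24]. The point of Lemma 12 is that its constants do not depend on $L$.

## 5 Proofs

### 5.1 Proof of Lemma 8

We bound the covariance of all tilts by a reflection coupling in the *space* variable [7], and then apply stochastic localisation [5]. Related estimates on convexity along the heat flow appear in [4, 6]. In this subsection, constants depend only on $m$ and $\ell$.

*Step 1: Discretisation.* Let $\varepsilon\le1/m$ be such that $2L/\varepsilon$ is an integer, and let $x_k=-L+k\varepsilon$ for $1\le k\le2L/\varepsilon$. Let $\varrho$ be the law of $X=(\sqrt\varepsilon\,u(x_k))_k$ under the measure proportional to $\exp(-\varepsilon\sum_kV(u(x_k)))\mathbb W$. Then $-\nabla^2\log\varrho\ge-K\,\mathrm{Id}$.

For $t\ge0$ and a vector $y$, let $\varrho^{t,y}\propto\exp(y\cdot X-t|X|^2/2)\varrho$. This tilt replaces $V$ at the point $x_k$ by
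$$V_k(a)=V(a)+t|a|^2/2-\varepsilon^{-1/2}y_k\cdot a,$$
which again satisfies Assumption 1(1). We claim that, uniformly in $L,\varepsilon,t,y$,
$$\mathrm{Cov}(\varrho^{t,y})\le C_0\,\mathrm{Id}.\tag{5.1}$$

*Step 2: The drift in space.* The tilted path measure is an $h$-transform of $\mathbb W$. Under it, $\mathrm du=-\nabla\mathcal U(x,u)\mathrm dx+\mathrm dB_x$, where
$$\mathcal U(x,a)=-\log\mathbb E_{\mathbb W}\Big[\exp\Big(-\varepsilon\sum_{x_k>x}V_k(u(x_k))\Big)\,\Big|\,u(x)=a\Big].$$
Let $\mathcal F(\kappa)$ be the class of functions $F_c+F_b$ with $\nabla^2F_c\ge\kappa\,\mathrm{Id}$ and $F_b$ Lipschitz with constant $\ell\kappa/m^2$. Adding $\varepsilon V_k$ maps $\mathcal F(\kappa)$ into $\mathcal F(\kappa+\varepsilon m^2)$.

The heat step $F\mapsto-\log(e^{s\Delta/2}e^{-F})$ maps $\mathcal F(\kappa)$ into $\mathcal F(\kappa/(1+s\kappa))$. Indeed, the image of $F_c$ is $\kappa/(1+s\kappa)$-convex by [3]. The difference between the images of $F_c+F_b$ and $F_c$ is $-\log\int e^{-F_b}\mathrm d\vartheta_a$, where
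$$\vartheta_a(\mathrm dy)\propto\exp\big(-F_c(y)-|y-a|^2/(2s)\big)\mathrm dy.$$
A synchronous coupling of the overdamped Langevin diffusions for $\vartheta_a$ and $\vartheta_{a'}$ gives $W_\infty(\vartheta_a,\vartheta_{a'})\le|a-a'|/(1+s\kappa)$. This yields the required Lipschitz constant.

Hence $\mathcal U(x,\cdot)\in\mathcal F(\kappa(x))$, where $\kappa(x)=\kappa_k/(1+(x_k-x)\kappa_k)$ on $[x_{k-1},x_k)$. The last $\kappa_k$ equals $\varepsilon m^2$, and
$$\kappa_{k-1}=\frac{\kappa_k}{1+\varepsilon\kappa_k}+\varepsilon m^2.$$
Going backwards, this sequence increases and stays below $2m$. It gains at least $\varepsilon m^2/2$ per step while it is below $m/\sqrt2$. Therefore $0\le\kappa(x)\le2m$ everywhere, and $\kappa(x)\ge m/3$ for $x\le L-3/m$.

*Step 3: Reflection coupling.* Let $r_0=2\ell/m^2$. Under reflection coupling, the distance $r$ of two copies of the diffusion satisfies
$$\mathrm dr\le\kappa(x)(r_0-r)\,\mathrm dx+2\,\mathrm d\tilde B_x$$
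until they meet. Define $f$ by $f(0)=0$ and $f'(r)=\exp(-(mr_0+1)(r\wedge2r_0))$. Then $f(r)$ is comparable to $r$.

The drift $2f''+\kappa(r_0-r)f'$ is at most $-2f'$ for $r<2r_0$, and at most $-\kappa rf'/2$ for $r>2r_0$. It is thus nonpositive, and bounded by $-c_1f$ for $x\le L-3/m$, with some $c_1>0$. Consequently, $a\mapsto\mathbb E[u(x')\,|\,u(x)=a]$ is $Ce^{-c_1(x'-x)}$-Lipschitz for $x'>x$.

For a vector $\eta$, the martingale $\mathbb E[\eta\cdot X\,|\,u(x'),x'\le x]$ is therefore a stochastic integral with respect to $B$. Its integrand is bounded by $C\sqrt\varepsilon\sum_{x_k>x}|\eta_k|e^{-c_1(x_k-x)}$. Itô's isometry and the Cauchy–Schwarz inequality give $\mathrm{Var}(\eta\cdot X)\le C_0|\eta|^2$, which is (5.1).

*Step 4: Localisation.* Let $\nu$ have a smooth density with respect to $\varrho$ that is bounded above and below. Observe $Y_t=tX+B_t$, and let $\nu_t$ and $\varrho_t=\varrho^{t,Y_t}$ be the posteriors for the priors $\nu$ and $\varrho$. Put $k(t)=\mathbb E_\nu H(\nu_t|\varrho_t)$. The chain rule and Girsanov's theorem for the observation process give
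$$k(0)-k(t)=\frac12\int_0^t\mathbb E_\nu\big|\mathrm{mean}(\nu_s)-\mathrm{mean}(\varrho_s)\big|^2\mathrm ds.$$
By (5.1), the logarithmic Laplace transform of $\varrho_s$ has Hessian at most $C_0\mathrm{Id}$. So (1.3) bounds the integrand by $2C_0k(s)$, and $k(t)\ge e^{-C_0t}k(0)$.

For $t=K+1$, the measure $\varrho_t$ is $1$-strongly log-concave. The Bakry–Émery criterion gives
$$k(t)\le\tfrac12\mathbb E_\nu\,\mathcal I(\nu_t|\varrho_t)=\tfrac12\mathcal I(\nu|\varrho),$$
because $\mathrm d\nu_t/\mathrm d\varrho_t\propto\mathrm d\nu/\mathrm d\varrho$ and $\mathbb E_\nu\nu_t=\nu$. Thus $\varrho$ satisfies $\mathrm{LSI}(\alpha)$ with $\alpha=e^{-C_0(K+1)}$.

Finally, apply this inequality to smooth functions of $(\varepsilon\sum_ke_j(x_k)u(x_k))_{j\le N}$. This is a linear image of $X$ under a map whose norm tends to one. Letting $\varepsilon\to0$ proves the lemma by dominated convergence. ∎

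### 5.2 Proof of Lemma 9

Let $\mathcal C$ be the class of smooth functions that are bounded away from zero and bounded together with all their derivatives. The flow of (4.3) has bounded derivatives, so $P^U_t$ preserves $\mathcal C$, locally uniformly in $t$. So does its adjoint $P^{U*}_t$, which is obtained by flipping $p$. By density and positivity, it suffices to consider $\varphi\in\mathcal C$.

*Step 1: An interpolation.* Put $Z=\int(P^U_T\varphi)^{2\Lambda}\mathrm d\mu_U$ and
$$f_t=Z^{-1}\,P^{U*}_t\big[(P^U_T\varphi)^{2\Lambda-1}\big]\cdot P^U_{T-t}\varphi\in\mathcal C,\qquad0\le t\le T.$$
Then $f_t\mu_U$ is the law at time $t$ of (4.3) with the additional bounded force $b_t=2\gamma\nabla_p\log P^U_{T-t}\varphi$. Let $a(t)^2=\int|b_t|^2f_t\,\mathrm d\mu_U$. By Itô's formula,
$$\mathcal A:=\frac1{4\gamma}\int_0^Ta^2\,\mathrm dt=\int f_T\log\varphi\,\mathrm d\mu_U-\int f_0\log P^U_T\varphi\,\mathrm d\mu_U.\tag{5.2}$$

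Let $\rho_t$ be the position marginal of $f_t\mu_U$. We split $H(t)=H(f_t\mu_U|\mu_U)$ as $H=H_q+H_p$, where $H_q=H(\rho_t|e^{-U})$ and $H_p$ is the mean conditional entropy of the velocity. Young's inequality and the Gaussian logarithmic Sobolev inequality give
$$H'=-\gamma\int\frac{|\nabla_pf|^2}f\,\mathrm d\mu_U+\int b\cdot\nabla_pf\,\mathrm d\mu_U\le-\gamma H_p+\frac{a^2}{2\gamma}.$$
Hence, for $0\le t\le T$,
$$H(T)-2\mathcal A\le H(t)\le H(0)+2\mathcal A,\qquad\gamma\int_0^TH_p\,\mathrm dt\le H(0)+2\mathcal A.\tag{5.3}$$

*Step 2: The envelope.* Define
$$\Phi(t)=\min_\sigma\Big\{H(\sigma|e^{-U})+\frac K2W_2(\rho_t,\sigma)^2\Big\}.$$
The minimum is attained by tightness and lower semicontinuity. The function $\Phi$ is continuous, since $t\mapsto\rho_t$ is continuous in $W_2$.

Let $\sigma$ be obtained from $\rho_t$ by running the overdamped Langevin dynamics for time $1/K$, and write $H_\sigma=H(\sigma|e^{-U})$. Then $H_\sigma\le e^{-2\alpha/K}H_q$. The Wasserstein speed of this flow is at most $\mathcal I^{1/2}$, see [21], so $KW_2(\rho_t,\sigma)^2\le H_q-H_\sigma$. Therefore
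$$0\le\Phi\le(1-\delta)H_q.\tag{5.4}$$

*Step 3: Second variation.* Let $\bar p$ and $\Theta$ be the conditional mean and covariance of $p$ given $q$, and let $\bar b$ be the conditional mean of $b$. Since $f_t\in\mathcal C$, these fields are bounded with bounded derivatives in $q$, the matrix $\Theta$ is uniformly positive, and $\partial_t\bar p$ grows at most linearly. The moment equations read
$$\partial_t\rho+\mathrm{div}(\rho\bar p)=0,\qquad\partial_t\bar p+\bar p\cdot\nabla\bar p=\bar b-\nabla U-\gamma\bar p-\rho^{-1}\mathrm{div}(\rho\Theta).$$

Fix $t\in(0,T)$ and write $\rho=\rho_t$. Let $\sigma$ be a minimiser for $\Phi(t)$, let $Y$ be the Brenier map from $\rho$ to $\sigma$, and put $W=W_2(\rho,\sigma)$. The flow $X_h$ of $\bar p$, started at time $t$, transports $\rho$ to $\rho_{t+h}$. The function $e(h)=\frac12\int|X_h-Y|^2\mathrm d\rho$ is $\mathcal C^2$, and
$$\Phi(t+h)\le H(\sigma|e^{-U})+Ke(h),\quad\text{with equality at }h=0.$$
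By the moment equations,
$$e''(0)+\gamma e'(0)=\int|\bar p|^2\mathrm d\rho+\int(q-Y)\cdot(\bar b-\nabla U)\,\mathrm d\rho-\int(q-Y)\cdot\mathrm{div}(\rho\Theta)\,\mathrm dq.$$

The distributional derivative of $Y$ is a positive semidefinite matrix measure. Let $\nabla Y$ be its absolutely continuous part. We integrate by parts with a cut-off, which can be removed because $q-Y\in L^2(\rho)$ and $|\mathrm{div}(\rho\Theta)|\le C(1+|q|)\rho$. Dropping the singular part, the last term, including its sign, is at most
$$\int\mathrm{tr}(\Theta-\nabla Y\,\Theta)\,\mathrm d\rho\le\int\big(\mathrm{tr}\,\Theta-d-\log\det\Theta-\log\det\nabla Y\big)\mathrm d\rho.$$
Here we applied $\lambda\ge1+\log\lambda$ to the eigenvalues of $\nabla Y\,\Theta$.

We now use three facts.

- Gaussian laws maximise entropy for given covariance, so $\int(|\bar p|^2+\mathrm{tr}\,\Theta-d-\log\det\Theta)\,\mathrm d\rho\le2H_p$.
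- McCann's identity $\rho=\sigma(Y)\det\nabla Y$, valid $\rho$-a.e. [18], gives $\int\log\det\nabla Y\,\mathrm d\rho=\int\rho\log\rho-\int\sigma\log\sigma$.
- Semiconvexity gives $\nabla U(q)\cdot(Y-q)\le U(Y)-U(q)+\frac K2|Y-q|^2$.

Together they yield
$$e''(0)+\gamma e'(0)\le2H_p-H_q+\Phi+Wa.$$
We have $KW^2/2\le\Phi\le H_q$, hence $KWa\le\delta KH_q/2+a^2/\delta$. With (5.4), we obtain
$$\Phi''+\gamma\Phi'\le K\Big(3H_p-\frac\delta2H\Big)+\frac{a^2}\delta,\tag{5.5}$$
in the sense that at every $t$ the function $\Phi$ is touched from above by a $\mathcal C^2$ function satisfying this inequality at $t$.

Then (5.5) also holds in the sense of distributions. To see this, subtract a $\mathcal C^2$ solution of the corresponding equality and pass to the time variable $-e^{-\gamma t}$. The result is a continuous function that has at every point an upper barrier with nonpositive second derivative. Such a function is concave.

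*Step 4: Conclusion.* We test (5.5) with $\chi(t)=\sin^2(\pi t/T)$. Both $\chi$ and $\chi'$ vanish at the endpoints, and
$$\int\chi=T/2,\qquad\int|\chi'|=2,\qquad\int|\chi''|=4\pi/T.$$
By (5.3) and (5.4),
$$\frac{\delta KT}4\big(H(T)-2\mathcal A\big)\le\Big(\frac{3K}\gamma+2\gamma+\frac{4\pi}T\Big)\big(H(0)+2\mathcal A\big)+\frac{4\gamma}\delta\mathcal A.$$
The prefactor on the left is $8K(\gamma+\gamma^{-1})$, and the first bracket on the right is at most $4K(\gamma+\gamma^{-1})$. Since $\delta\le1/2$,
$$H(T)\le\tfrac12H(0)+\big(3+\tfrac1{2\delta}\big)\mathcal A\le\tfrac12H(0)+\Lambda\mathcal A.\tag{5.6}$$

By (5.2) and $f_0=(P^U_T\varphi)^{2\Lambda}/Z$, the right-hand side of (5.6) equals $\Lambda\int f_T\log\varphi\,\mathrm d\mu_U-\frac12\log Z$. By (1.3), the left-hand side is at least $\Lambda\int f_T\log\varphi\,\mathrm d\mu_U-\log\int\varphi^\Lambda\mathrm d\mu_U$. Hence $Z^{1/2}\le\int\varphi^\Lambda\mathrm d\mu_U$, as claimed. ∎

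### 5.3 Proof of Lemma 10

Fix $L$. We identify $\mathbb R^{nN}$ with the span of the first $N$ modes, with orthogonal projection $\Pi_N$, and put $\Omega=\mathrm{diag}(\omega_j^2)_{j\le N}$. Under $\mathbb W$, we have $u=q+\zeta$ with independent Gaussian low and high modes.

*Step 1: Effective potentials.* The density of $\rho_N$ is proportional to $e^{-q\cdot\Omega q/2}\,\mathbb E\,e^{-\mathcal V(q+\zeta)}$. Thus $U_N=-\log\rho_N$ satisfies
$$\nabla U_N(q)=\Omega q+F_N(q),\qquad F_N=\mathbb E_{\mu_L}[\Pi_N\nabla V(u)\,|\,q].$$
Take $N$ so large that $\omega_{N+1}^2>K$. Then $e^{K\|\zeta\|_2^2/2}\,\mathrm{Law}(\zeta)$ is a multiple of a Gaussian measure. Since $\mathcal V(u)+K\|u\|_2^2/2$ is convex, Prékopa's theorem shows that $U_N+K|q|^2/2$ is convex.

For $\varepsilon\le1/(2K)$, let $e^{-U_{N,\varepsilon}}$ be the density of $q^\varepsilon=q+\sqrt\varepsilon\,\eta$, where $q\sim\rho_N$ and $\eta$ is an independent standard Gaussian vector. The conditional law of $q$ given $q^\varepsilon$ is $(\varepsilon^{-1}-K)$-strongly log-concave. Therefore its cumulants of order at least two are bounded, and
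$$\nabla^2U_{N,\varepsilon}=\varepsilon^{-1}\mathrm{Id}-\varepsilon^{-2}\mathrm{Cov}(q\,|\,q^\varepsilon)\ge-2K\,\mathrm{Id}.$$
The higher derivatives of $U_{N,\varepsilon}$ are multiples of the higher cumulants, so they are bounded. By Lemma 8 and tensorisation, $e^{-U_{N,\varepsilon}}$ satisfies $\mathrm{LSI}(\alpha/2)$. Hence Lemma 9 applies with $(2K,\alpha/2)$.

*Step 2: Approximating dynamics.* Let $z^N$ be the stationary process whose first $N$ modes solve (4.3) with potential $U_{N,\varepsilon}$, and whose other modes solve the linear equation with $V=0$. Let $\mu^N$ be its law at a fixed time. This process solves (1.1) on $I_L$, with $g\equiv0$ and the additional force
$$b^N=\nabla V(u)-\big(\nabla U_{N,\varepsilon}(\Pi_Nu)-\Omega\Pi_Nu\big).$$
We claim that $\varepsilon=\varepsilon_N$ can be chosen such that
$$\|\mu^N-\mu_L\|_{\rm TV}\to0\quad\text{and}\quad\mathbb E_{\mu^N}\|b^N\|_2^2\to0.\tag{5.7}$$

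First consider $\varepsilon=0$. Put $D=e^{-\mathcal V}/Z_L$. The position marginal of $\mu^N$ has density $D_N=\mathbb E_{\mathbb W}[D|q]\le Z_L^{-1}$ with respect to $\mathbb W$. By martingale convergence, $D_N\to D$ in $L^1(\mathbb W)$ and $\|\nabla V(u)-F_N\|_2\to0$ almost surely. Jensen's inequality gives
$$\mathbb E_{\mathbb W}\big[D_N\|F_N\|_2^4\big]\le\mathbb E_{\mu_L}\|\nabla V(u)\|_2^4<\infty.$$
So $D_N\|\nabla V(u)-F_N\|_2^2$ is bounded in $L^2(\mathbb W)$, and it tends to zero in $L^1(\mathbb W)$. This is (5.7) for $\varepsilon=0$.

Now fix $N$ and let $\varepsilon\to0$. Then $e^{-U_{N,\varepsilon}}\to\rho_N$ in $L^1$, and $\nabla V(q^\varepsilon+\zeta)\to\nabla V(q+\zeta)$ in mean square. Also,
$$\nabla U_{N,\varepsilon}(q^\varepsilon)=\mathbb E[\nabla U_N(q)\,|\,q^\varepsilon]\to\nabla U_N(q)$$
in mean square, as one sees by approximating $\nabla U_N$ in $L^2(\rho_N)$ by Lipschitz functions. A diagonal choice of $\varepsilon_N$ proves (5.7).

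*Step 3: Passage to the limit.* By (4.2), (5.7) and Pinsker's inequality, the law of $z^N$ converges to $\mathbf P_{\mu_L}$ in total variation on every bounded time interval. So under $\mathbf P_{\mu_L}$ the solution is global and stationary.

Let $\varphi,\psi$ be bounded functions of finitely many modes. For large $N$, Lemma 9 gives
$$\mathbb E[\psi(z^N_0)\varphi(z^N_T)]\le\|\psi\|_{L^{(2\Lambda)'}(\mu^N)}\|\varphi\|_{L^\Lambda(\mu^N)}.$$
We let $N\to\infty$. Since the modes generate the Borel $\sigma$-algebra of $\mathcal X_L$, we obtain $\|P^L_T\varphi\|_{L^{2\Lambda}(\mu_L)}\le\|\varphi\|_{L^\Lambda(\mu_L)}$ for all $\varphi$.

To deduce (4.4), let $\nu=\mathrm{Law}(z_0)$ have finite entropy, and let $\varphi=e^{\psi/\Lambda}$ with $\psi$ bounded. We apply (1.3) on path space and then on $\mathcal X_L$:
$$\begin{aligned}\mathbb E\,\psi(z_T)&\le\Lambda H(\mathrm{Law}(z)|\mathbf P_\nu)+\Lambda\int\log P^L_T\varphi\,\mathrm d\nu\\&\le\Lambda H(\mathrm{Law}(z)|\mathbf P_\nu)+\tfrac12H(\nu|\mu_L)+\tfrac12\log\int(P^L_T\varphi)^{2\Lambda}\mathrm d\mu_L.\end{aligned}$$
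The last term is at most $\log\int e^\psi\mathrm d\mu_L$. Taking the supremum over $\psi$ and using (4.2) gives (4.4). ∎

### 5.4 Proofs of Section 4.3

*Proof of Lemma 11.* All entropies are relative to $\mu_L$. By (4.2) and Lemma 10, solutions whose initial law has finite entropy are global, and
$$H(\nu Q^L_{jT})\le2^{-j}H(\nu)+2A.$$
If $g\equiv0$, Pinsker's inequality finishes the proof.

In general, let $E=8A+4$, choose an integer $k$ with $2^{-k}E\le1/32$, and set $T_1=kT$. Let $\nu,\nu'$ have entropy at most $E$. Then $\nu P^L_{T_1}$ and $\nu'P^L_{T_1}$ are within distance $1/8$ of $\mu_L$ in total variation. Girsanov's theorem and the Cauchy–Schwarz inequality give, for every Borel set $\Gamma$,
$$\nu P^L_{T_1}(\Gamma)^2\le\nu Q^L_{T_1}(\Gamma)\,e^{T_1\|G\|_{L^2}^2/(2\gamma)},$$
and likewise for $\nu'$. One of $\Gamma$ and $\Gamma^c$ has $\mu_L$-measure at least $1/2$. Therefore
$$\nu Q^L_{T_1}(\Gamma)+\nu'Q^L_{T_1}(\Gamma^c)\ge\eta:=(3/8)^2e^{-T_1\|G\|_{L^2}^2/(2\gamma)}.$$

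Consequently there are probability measures $\vartheta,\nu_1,\nu_1'$ with
$$\nu Q^L_{T_1}=\eta\vartheta+(1-\eta)\nu_1,\qquad\nu'Q^L_{T_1}=\eta\vartheta+(1-\eta)\nu_1'.$$
The entropy of a mixture of two measures is at least the mixture of their entropies minus $\log2$. Thus $H(\nu_1)\le2(E/4+2A+\log2)\le E$, and the same bound holds for $\nu_1'$. By iteration,
$$\|\nu Q^L_{jT_1}-\nu'Q^L_{jT_1}\|_{\rm TV}\le(1-\eta)^j.$$

If the initial entropies are at most $h$, they fall below $E$ after time $T\lceil\log_2(1+h)\rceil$. So the distance at time $t$ is at most $C(1+h)^\theta e^{-c't}$ for some $\theta,c'>0$. Since it is also at most one, we can arrange $\theta\le1/2$ by decreasing $c'$.

The entropies of $\mu_LQ^L_s$ are bounded in $s$. Hence this family is Cauchy in total variation as $s\to\infty$. Its limit $\pi_L$ is invariant, and $H(\pi_L)\le2A$ by lower semicontinuity. Choosing $\nu'=\pi_L$ completes the proof. ∎

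*Proof of Lemma 12.* Write $\mathcal E=\mathcal E_L(z)$. The first bound follows from (4.1), for as long as the solution exists. In particular, $|u_t-\tilde u_t|\le e^{-\gamma t/2}$.

By (4.5), the process $\tilde z$ solves (1.1) on $I_L$ with the additional force
$$b'=\nabla V(\tilde u)-\nabla V(u)+g(\cdot,u)-g(\cdot,\tilde u)+\tfrac{\gamma^2}4(u-\tilde u).$$
Assumption 1(3) and Assumption 2 give
$$\|b'_t\|_2^2\le Ce^{-\gamma t}\big(L+\mathcal V(\tilde u_t)\big).\tag{5.8}$$
Equivalently, $\tilde z$ solves the equation without $g$, with the additional force $b=g(\cdot,\tilde u)+b'$.

Let $\tau_k$ be the first time at which $\sup|u|\ge k$. Let $\tilde z^k$ start in $\tilde z_0$ and solve the equation without $g$, with the force $b\mathbf 1_{\{t<\tau_k\}}$. It agrees with $\tilde z$ up to time $\tau_k$. By (4.2) and the chain rule, the entropy of its law on $[0,t]$ relative to $\mathbf P_{\mu_L}$ is at most
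$$h_k(t)=\mathcal E+\frac1{4\gamma}\mathbb E\int_0^{t\wedge\tau_k}\|b_s\|_2^2\,\mathrm ds<\infty.$$
In particular, $\tilde z^k$ is global.

By stationarity of $\mathbf P_{\mu_L}$ and (1.3),
$$\mathbb E\,\mathcal V(\tilde u^k_t)\le h_k(t)-\log Z_L\le Ch_k(t).$$
Inserting this in (5.8) yields
$$h_k(t)\le\mathcal E+Ct+C\int_0^te^{-\gamma s}h_k(s)\,\mathrm ds.$$
By Grönwall's inequality, $h_k(t)\le C(\mathcal E+t)$ uniformly in $k$. Another application of (1.3) gives
$$\mathbb P(\tau_k\le t)\le\frac{h_k(t)+\log2}{-\log\mathbf P_{\mu_L}\big(\sup_{[0,t]\times I_L}|u|\ge k-1\big)}\longrightarrow0\qquad\text{as }k\to\infty.$$
So the solution is global. Letting $k\to\infty$, we also obtain
$$H(\mathrm{Law}(\tilde z_s)|\mu_L)\le C(\mathcal E+s),\qquad\mathbb E\|b'_s\|_2^2\le Ce^{-\gamma s}(\mathcal E+s).$$

Let $\nu=\mathrm{Law}(\tilde z_{t/2})$. We apply (4.2) on $[t/2,t]$ to the equation with $g$, and then Lemma 11:
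$$\begin{aligned}\|\mathrm{Law}(\tilde z_t)-\nu Q^L_{t/2}\|_{\rm TV}&\le C(\mathcal E+t)^{1/2}e^{-\gamma t/4},\\ \|\nu Q^L_{t/2}-\pi_L\|_{\rm TV}&\le C(\mathcal E+t)^{1/2}e^{-c't/2}.\end{aligned}$$
The triangle inequality gives the second bound of the lemma. ∎

### 5.5 Proofs of Section 2 and Section 3

*Proof of Theorem 6.* For $z\in\mathcal X$, define $z^L\in\mathcal X_L$ by $u^L(x)=\min(1,x+L)u(x)$ and $w^L=w-w(L)$. The solution on $I_L$ started in $z^L$ is global by Lemma 12. In the region $|x|+t\le L-1$, it solves (2.2) with initial state $z$. These solutions are consistent, so they define the unique global solution on the line.

*Step 1: The cost of the initial state.* We show that
$$\mathcal E_L(z^L)\le CL\,M_L(z)^{2/\beta}.\tag{5.9}$$
Let $B$ be a Brownian motion started at one endpoint of $I_L$. Let $f$ vanish at this endpoint and have $\beta$-Hölder constant at most $M\ge1$ on scales up to one.

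Interpolate $f$ linearly on a grid whose mesh is at most $(8M)^{-1/\beta}$ and comparable to this number. The interpolant $\bar f$ satisfies $\sup|f-\bar f|\le1/4$ and $\|\bar f'\|_2^2\le CLM^{2/\beta}$. The Cameron–Martin formula and symmetry give
$$\mathbb P(\sup|B-f|\le\tfrac12)\ge e^{-\|\bar f'\|_2^2/2}\,\mathbb P(\sup|B|\le\tfrac14)\ge e^{-CLM^{2/\beta}}.$$

We apply this twice under the Gaussian reference measure of $\mu_L$. The first application is to the position $\tilde u$, with $f=u^L$. The second, conditionally on $\tilde u$, is to the Brownian motion $-\int_x^L\tilde v$, with $f=w^L+\frac\gamma2\int_x^L\tilde u$. On the resulting event, $\tilde z\in\mathcal B_{z^L}$ and $\mathcal V(\tilde u)\le CLM_L(z)^4$. Since $Z_L\le1$ and $2/\beta>4$, this proves (5.9).

*Step 2: Convergence.* Let $L\ge R+t+1$. On the window $[-R,R]$, the solutions on the line and on $I_L$ agree at time $t$. Since $|\cdot|_R\le3\|\cdot\|$, Lemma 12 and (5.9) give
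$$d_R(\delta_zQ_t,\pi_L)\le C\sqrt L\;M_L(z)^{1/\beta}e^{-ct}.\tag{5.10}$$
Taking $z=0$ and $t=L-R-1$, we find
$$d_R(\pi_L,\pi_{L'})\le C\sqrt L\,e^{-c(L-R)}\qquad\text{for }L\le L'\le L+1.$$
Hence $\pi_L$ converges on every window. The limits are consistent and define a probability measure $\pi$ on $\mathcal X$ with $d_R(\pi_L,\pi)\le C\sqrt L\,e^{-c(L-R)}$. Combining this with (5.10) for $L=R+t+1$, and halving $c$, proves the bound of the theorem.

*Step 3: Invariance and uniqueness.* Let $\varphi$ be bounded, continuous and dependent on a bounded window only. Then $Q_s\varphi$ has the same properties, so
$$\pi(Q_s\varphi)=\lim_{t\to\infty}Q_{t+s}\varphi(0)=\pi(\varphi).$$
Thus $\pi$ is invariant.

The operator $-\frac12\Delta+V$ has discrete spectrum and a simple ground state. By the Feynman–Kac formula and the spectral theorem, $\mu_L\to\mu$ on every window. Lower semicontinuity on each window and Lemma 11 then give $H(\pi|\mu)\le2A$.

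Under $\mu$, the Hölder norms on unit intervals are stationary and integrable. By the Borel–Cantelli lemma, $M_R(z)=O(R^2)$ almost surely. So $\mu$ is tempered, and so is $\pi\ll\mu$.

Finally, let $\pi'$ be any tempered invariant probability measure. By dominated convergence,
$$d_R(\pi',\pi)\le\int d_R(\delta_zQ_t,\pi)\,\pi'(\mathrm dz)\longrightarrow0\qquad\text{as }t\to\infty.$$
This holds for every $R$, so $\pi'=\pi$. ∎

*Proof of Theorem 2.* If $g\equiv0$, then $A=0$ and $\pi=\mu$. The preceding proof gives the rate $\frac12\min\big(\gamma/5,(\log2)/(6T)\big)$. Here $T=32(\gamma+\gamma^{-1})/\delta$, and $\delta$ depends only on $m,\ell,K$. This rate is at least $c_0\min(\gamma,\gamma^{-1})$. ∎

## References

1. R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. *Comm. Pure Appl. Math.* 77, 2024.
2. R. Bauerschmidt, B. Dagallier and H. Weber. Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.
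3. H. J. Brascamp and E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* 22, 1976.
4. G. Brigati and F. Pedrotti. Heat flow, log-concavity, and Lipschitz transport maps. arXiv:2404.15205.
5. Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. arXiv:2203.04163.
6. G. Conforti. Weak semiconvexity estimates for Schrödinger potentials and logarithmic Sobolev inequality for Schrödinger bridges. *Probab. Theory Related Fields* 189, 2024.
7. A. Eberle. Reflection couplings and contraction rates for diffusions. *Probab. Theory Related Fields* 166, 2016.
8. A. Eberle, A. Guillin and R. Zimmer. Couplings and quantitative contraction rates for Langevin dynamics. *Ann. Probab.* 47, 2019.
9. P. Gao. Polynomial mixing for the white-forced wave equation on the whole line. arXiv:2412.13230.
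10. M. Hairer, J. C. Mattingly and M. Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. *Probab. Theory Related Fields* 149, 2011.
11. R. Holley and D. Stroock. Logarithmic Sobolev inequalities and stochastic Ising models. *J. Stat. Phys.* 46, 1987.
12. J. Lehec. Representation formula for the entropy and functional inequalities. *Ann. Inst. Henri Poincaré Probab. Stat.* 49, 2013.
13. B. Li and J. Lu. Space-time log-Sobolev inequality and hypocoercive hypercontractivity for underdamped Langevin dynamics. arXiv:2605.25083.
14. B. Li and J. Lu. Space-time HWI inequalities and the Wasserstein current for kinetic equations. arXiv:2611.04831.
15. R. Liu and K. Lu. Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise. arXiv:2608.28459.
16. J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933.
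17. D. Martirosyan. Exponential mixing for the white-forced damped nonlinear wave equation. arXiv:1404.4697.
18. R. J. McCann. A convexity principle for interacting gases. *Adv. Math.* 128, 1997.
19. H. P. McKean and K. L. Vaninsky. Statistical mechanics of nonlinear wave equations. In *Trends and Perspectives in Applied Mathematics*, Springer, 1994.
20. T. Oh, L. Tolomeo, Y. Wang and G. Zheng. Hyperbolic $P(\Phi)_2$-model on the plane. arXiv:2211.03735.
21. F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173, 2000.
22. S. Ryang, T. Saito and K. Shigemoto. Canonical stochastic quantization. *Prog. Theor. Phys.* 73, 1985.
23. K. Seong. Exponential ergodicity for the stochastic hyperbolic sine-Gordon equation on the circle. arXiv:2308.01378.
24. L. Tolomeo. Unique ergodicity for a class of stochastic hyperbolic equations with additive space-time white noise. arXiv:1811.06294.
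25. L. Tolomeo. Ergodicity for the hyperbolic $P(\Phi)_2$-model. arXiv:2310.02190.
26. C. Villani. Hypocoercivity. *Mem. Amer. Math. Soc.* 202, 2009.
27. B. Zegarliński. The strong decay to equilibrium for the stochastic dynamics of unbounded spin systems on a lattice. *Comm. Math. Phys.* 175, 1996.
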